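\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}

\title{A bilinear approach to product-free sets in special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite field with $q$ elements and let $n\geq 12$. We show that the largest product-free subset of $\SL_n(F)$, or of $\PSL_n(F)$, has density comparable to $q^{-\lfloor (n-1)/2\rfloor}$, with constants independent of $n$ and $q$. Gowers' upper bound has the exponent $(n-1)/3$ and Kedlaya's construction has the exponent $(n-1)/2$, so for even $n$ neither is sharp. Our upper bound parallels Lewko's bilinear method from finite field restriction theory. We split a set into pieces which either do not concentrate on cosets of vector stabilizers, or are made of dense subsets of such cosets. The former are controlled by a bilinear estimate for the cone of rank one matrices, and the latter by a geometric argument.
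\end{abstract}

\maketitle

\section{Introduction}

A subset $A$ of a finite group $G$ is called product-free if $gh\notin A$ for all $g,h\in A$. The problem of determining the largest density $\alpha(G)$ of such a set goes back to Babai and S\'os \cite{BS}. Its history is described in Kedlaya's survey \cite{Ke2}, and several questions about it appear in Green's problem list \cite{Gr}.

There are two general estimates. Gowers \cite{Go} proved that $\alpha(G)\leq k^{-1/3}$, where $k$ is the least dimension of a nontrivial representation of $G$. Kedlaya \cite{Ke} proved that $\alpha(G)\gtrsim m^{-1/2}$ if $G$ acts transitively on $m>1$ points. His examples have the form
\begin{equation}\label{eq:ked}
\{g\in G : gx_0\in U,\ gU\cap U=\emptyset\},
\end{equation}
where $x_0$ is a point and $U$ is a random set of about $m^{1/2}$ points. Let $F$ be a field with $q$ elements. For $\SL_n(F)$ we have $k\gtrsim q^{n-1}$ by \cite{LS}, and the action on projective space has $m\leq 2q^{n-1}$. Therefore
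\begin{equation}\label{eq:old}
q^{-(n-1)/2}\lesssim \alpha(\SL_n(F))\lesssim q^{-(n-1)/3}.
\end{equation}

The same gap arises for the alternating groups, where it has been closed. Eberhard \cite{Eb} showed that Kedlaya's bound is correct there up to logarithms, and Keevash, Lifshitz and Minzer \cite{KLM} found the extremal sets in large degree. For $\SL_n(F)$, Evra, Kindler and Lifshitz \cite{EvKL} have obtained results on product-free sets that satisfy a pseudorandomness hypothesis. As far as we are aware, \eqref{eq:old} has remained the best estimate for general sets, and the order of magnitude of $\alpha(G)$ has not been determined for any infinite family of simple groups of Lie type.

Our result is as follows.

\begin{theorem}\label{thm:main}
Let $F$ be a finite field with $q$ elements, and suppose that $n\geq 12$ or $n\in\{4,10\}$. Then
$$ q^{-\lfloor (n-1)/2\rfloor}\lesssim \alpha(\PSL_n(F))\leq \alpha(\SL_n(F))\lesssim q^{-\lfloor (n-1)/2\rfloor},$$
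where the implied constants are absolute.
\end{theorem}

For odd $n$ the theorem says that Kedlaya's bound is sharp. For even $n$ the answer exceeds his bound by the factor $q^{1/2}$. When $n=4$ only the lower bound is new, and it shows that Gowers' inequality is sharp up to a constant for the simple groups $\PSL_4(F)$.

Gowers' inequality is an $L^2$ estimate, and it plays the part that the Stein--Tomas theorem plays in the finite field restriction problem of Mockenhaupt and Tao \cite{MT}. We go beyond it by an argument similar in outline to the method that Lewko \cite{Le1} introduced for the paraboloid in $F^3$. He cuts a function into slices and estimates the $L^2$ norms of products of slices. The resulting bound is efficient unless the underlying set concentrates on lines. A greedy algorithm then separates out the pieces that do concentrate on lines, and on those a second estimate is efficient. In the restriction problem this argument was later combined with incidence bounds \cite{Le2}, and its exponent over prime fields has since been improved using the sharp Szemer\'edi--Trotter theorem of \cite{Le3, MX}. We do not need these incidence theorems.

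In our setting the paraboloid is replaced by the cone of rank one matrices, and the lines by the cosets $\{g: gx=y\}$ and their transposes. Section \ref{sec:bil} gives the bilinear estimate, which handles sets that concentrate on no such coset. Section \ref{sec:geo} gives the greedy decomposition and the second estimate. Three further ideas come from earlier work. The reduction to the natural permutation representation follows \cite{Eb}. The use of signs to isolate a set that is concentrated on the images of a single point follows \cite{KLM}. The bilinear estimate is a form, with explicit dependence on $q$, of the degree one case of the hypercontractive inequalities in \cite{KMS, EKL}.

We point out one difference from the alternating groups. Eberhard's proof applies to three unrelated sets, whereas the three set version of Theorem \ref{thm:main} is false. Let $n=3j$, let $W\subset F^n$ be a subspace of dimension $2j$, let $W'$ be a hyperplane in $W$, and fix $x_0\neq0$. Put
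$$A_1=\{g: gx_0\in W\},\qquad A_2=\{g: gW\cap W\subseteq W'\},\qquad A_3=\{g: gx_0\in W\setminus W'\}.$$
Each of these sets has density $\gtrsim q^{-n/3}$, and $A_2A_1$ is disjoint from $A_3$. A proof must therefore use that the three sets coincide. The decomposition does this: every piece of a product-free set is product-free, so different kinds of pieces never have to be multiplied together.

\section{Background and Notation}

Throughout we write $G=\SL_n(F)$ and
$$d=\lfloor (n-1)/2\rfloor .$$
All implied constants are absolute. Let $V=F^n$, let $X=V\setminus\{0\}$, and let $\PP$ be the projective space of $V$. We put $N=|\PP|$, so that $|X|=(q-1)N$ and $q^{n-1}\leq N\leq 2q^{n-1}$. The space of all $n\times n$ matrices over $F$ is denoted by $\M$. We write $\E_B$ for the average over a nonempty set $B$, and $\mu(B)=|B|/|G|$ for the density of $B\subseteq G$. If $A\subseteq G$ is product-free, then so are $A^{-1}$, the transposed set $A^T$, and all subsets of $A$.

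Until the end of Section \ref{sec:proof} we assume that $n=10$ or $n\geq 12$. Checking the cases $n=2d+1$, $d\geq 6$ and $n=2d+2$, $d\geq4$ gives
\begin{equation}\label{eq:num}
q^{2d}\leq N,\qquad q^{2+d}\leq N^{2/3},\qquad q^{6+9d}\leq N^5 .
\end{equation}

For $x,y\in X$ let
$$G_{x,y}=\{g\in G: gx=y\},\qquad \M_{x,y}=\{g\in\M : gx=y\}.$$
We call the sets $G_{x,y}$ \emph{flats}. Each flat has density $|X|^{-1}$, and $G_{x,y}=G_{x',y'}$ exactly when $(x',y')$ is a scalar multiple of $(x,y)$. For a nonempty set $B\subseteq G$ define
$$M_B(x,y)=\frac{|\{g\in B: gx=y\}|}{|B|}\quad (x\in X,\ y\in V),\qquad D_B(x,y)=M_B(x,y)-\frac1{|X|}\quad (x,y\in X).$$
The matrix $M_B$ is doubly stochastic on $X\times X$. Since $|X|^{-1}$ is the mean of $M_B(x,\cdot)$ over $X$, we have
\begin{equation}\label{eq:row}
\sum_{y\in X}D_B(x,y)^2\leq \sum_{y\in V}\big(M_B(x,y)-q^{-n}\big)^2 .
\end{equation}
For real matrices indexed by $X\times X$ we set
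$$\T(R_1,R_2,R_3)=\sum_{x,y,z\in X}R_1(x,y)R_2(y,z)R_3(x,z).$$
Writing $\|\cdot\|$ for the Hilbert--Schmidt norm of a matrix, Cauchy--Schwarz gives
\begin{equation}\label{eq:HS}
|\T(R_1,R_2,R_3)|\leq \|R_1\|\,\|R_2\|\,\|R_3\|.
\end{equation}

Next we recall the small representations of $G$. For a character $\chi$ of $F^*$, let $\pi_\chi$ be the representation of $G$ on the functions $f:X\to\mathbb{C}$ with $f(tx)=\chi(t)f(x)$. When $\chi=1$ we also require $f$ to have mean zero. Then $\dim\pi_1=N-1$, and $\dim\pi_\chi=N$ for $\chi\neq1$. The permutation representation on $X$ is the sum of the trivial representation and the $\pi_\chi$. There are $q$ summands and $G$ has $q$ orbits on $X\times X$, so the summands are irreducible and pairwise inequivalent. The only deep result we use is the following consequence of the classification of the characters of smallest degree by Tiep and Zalesskii \cite[Theorem 3.1]{TZ}.

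\begin{theorem}\label{thm:TZ}
Let $n\geq 10$. A nontrivial irreducible complex representation of $\SL_n(F)$ that is not one of the $\pi_\chi$ has dimension at least
$$\frac{(q^n-1)(q^{n-1}-q^2)}{(q-1)(q^2-1)}\geq \tfrac12 q^{2n-4}.$$
\end{theorem}

This reduces our problem to a statement about the matrices $D_B$.

\begin{lemma}\label{lem:red}
Let $K\geq1$, and let $B_1,B_2,B_3$ be subsets of a product-free set in $G$, each of density at least $Kq^{-d}$. Then
$$N\,\T(D_{B_1},D_{B_2},D_{B_3})=-1+O(K^{-3/2}).$$
\end{lemma}

\begin{proof}
Let $g_i$ be independent uniformly random elements of $B_i$. For an irreducible unitary representation $\pi$ put $\pi(B_i)=\E\,\pi(g_i)$ and
$$t_\pi=\E\tr\pi(g_3^{-1}g_2g_1)=\tr\big(\pi(B_3)^*\pi(B_2)\pi(B_1)\big).$$
Since $g_3^{-1}g_2g_1$ is never the identity, $\sum_\pi(\dim\pi)\,t_\pi=0$. By Plancherel's theorem and \eqref{eq:num},
$$\sum_\pi(\dim\pi)\|\pi(B_i)\|^2=\mu(B_i)^{-1}\leq K^{-1}N^{1/2}.$$
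The representations in Theorem \ref{thm:TZ} have dimension $\gtrsim N^{3/2}$, so they satisfy $\|\pi(B_2)\|\lesssim K^{-1/2}N^{-1/2}$. By Cauchy--Schwarz, their total contribution to $\sum_\pi(\dim\pi)\,t_\pi$ is $O(K^{-3/2})$. Plancherel's theorem also gives $|t_{\pi_1}|\leq (K^{-1}N^{1/2}/(N-1))^{3/2}\lesssim K^{-3/2}$. Hence
$$1+N\sum_\chi t_{\pi_\chi}=O(K^{-3/2}).$$
The character of the permutation representation counts fixed points, so
$$1+\sum_\chi t_{\pi_\chi}=\E\,|\{x\in X: g_2g_1x=g_3x\}|=\T(M_{B_1},M_{B_2},M_{B_3})=1+\T(D_{B_1},D_{B_2},D_{B_3}).$$
The last step uses that the matrices $M_{B_i}$ are doubly stochastic.
\end{proof}

Finally, we need to compare averages over $G$ with averages over the vector space $\M$. We say that a function on $\M$ has degree at most $r$ if it is a linear combination of functions, each of which depends only on the restriction of $g$ to some subspace of $V$ of dimension at most $r$. Degrees add under multiplication.

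\begin{lemma}\label{lem:transfer}
Let $\Phi:\M\to\mathbb{R}$ have degree at most $1$.
\begin{enumerate}
\item If $B\subseteq G$ is nonempty, then $(\E_B\Phi)^4\leq 4\mu(B)^{-1}\,\E_{\M}\Phi^4$.
\item If $B\subseteq G_{x,y}$ and $|B|\geq\delta|G_{x,y}|>0$, then $(\E_B\Phi)^2\leq 4\delta^{-1}\,\E_{\M_{x,y}}\Phi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi\geq0$ have degree at most $4$. For $r\leq 4<n$, both $G$ and $\GL_n(F)$ are transitive on linearly independent $r$-tuples, so $\Psi$ has the same average over the two groups. The density of $\GL_n(F)$ in $\M$ is at least $\prod_{i\geq1}(1-q^{-i})>1/4$. Thus $\E_G\Psi\leq 4\E_\M\Psi$. Taking $\Psi=\Phi^4$ and using H\"older's inequality gives (1). Taking $\Psi=1_{\M_{x,y}}\Phi^2$ gives $|X|^{-1}\E_{G_{x,y}}\Phi^2\leq 4q^{-n}\E_{\M_{x,y}}\Phi^2$, and (2) follows by Cauchy--Schwarz.
\end{proof}

\section{A Bilinear Estimate}\label{sec:bil}

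By Lemma \ref{lem:red} and \eqref{eq:HS}, a set $B$ of density much larger than $q^{-d}$ cannot be product-free if $N\|D_B\|^2$ is much smaller than $N^{1/3}$. Plancherel's theorem gives only $N\|D_B\|^2\lesssim\mu(B)^{-1}$, which leads back to Gowers' bound. In this section we improve on that estimate.

Fix a nontrivial additive character $e$ of $F$, and let $\mathcal{C}\subset\M$ be the cone of matrices of rank one. For $a:\mathcal{C}\to\mathbb{C}$ we consider the Fourier extension
$$u(g)=\sum_{\xi\in\mathcal{C}}a(\xi)\,e(\tr \xi g),\qquad g\in\M.$$
The norms $\|\cdot\|_p$ in this section are taken with respect to the uniform probability measure on $\M$. A matrix $\xi=x\phi^T$ in $\mathcal{C}$ has a column space $[x]\in\PP$ and a row space $[\phi]\in\PP$, and $\tr\xi g=\phi\cdot gx$. The cone can therefore be sliced in two ways. Let $u_x$ be the part of the sum with column space $[x]$, let $u^\phi$ be the part with row space $[\phi]$, and let $u_x^\phi$ be the part with both. Sums over these indices run over $\PP$. By orthogonality,
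\begin{equation}\label{eq:orth}
\|u\|_2^2=\sum_{\xi\in\mathcal{C}}|a(\xi)|^2=\sum_x\|u_x\|_2^2=\sum_\phi\|u^\phi\|_2^2=\sum_{x,\phi}\|u_x^\phi\|_2^2 .
\end{equation}

We estimate the product $u\times u$ in $L^2$. Interactions that are off the diagonal in both slicings can be counted directly, and the others are expressed through the individual slices.

\begin{proposition}\label{prop:bil}
For every $a:\mathcal{C}\to\mathbb{C}$,
$$\|u\times u\|_2^2\leq (q^2+q+1)\|u\|_2^4+3\Big(\sum_x\|u_x\|_4^4+\sum_\phi\|u^\phi\|_4^4+\sum_{x,\phi}\|u_x^\phi\|_4^4\Big).$$
\end{proposition}

\begin{proof}
The left side equals $\sum_{\eta\in\M}|b(\eta)|^2$, where $b(\eta)=\sum_{\xi+\xi'=\eta}a(\xi)a(\xi')$. Only matrices $\eta$ of rank at most two contribute. By Cauchy--Schwarz, $|b(0)|^2\leq\|u\|_2^4$.

Suppose that $\eta=x_1\phi_1^T+x_2\phi_2^T$ has rank two. Then $x_1,x_2$ is a basis of the column space of $\eta$, and the two summands are determined by $\eta$ and the ordered pair $([x_1],[x_2])$. So $\eta$ has at most $q(q+1)$ representations as $\xi+\xi'$. By Cauchy--Schwarz, the matrices of rank two contribute at most $q(q+1)\|u\|_2^4$.

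Now suppose that $\eta=x\phi^T$ has rank one. In a representation $\eta=x_1\phi_1^T+x_2\phi_2^T$, the pairs $x_1,x_2$ and $\phi_1,\phi_2$ cannot both be linearly independent. Hence $[x_1]=[x_2]=[x]$ or $[\phi_1]=[\phi_2]=[\phi]$. By inclusion-exclusion, $b(\eta)$ is the coefficient of $e(\tr\eta g)$ in
$$(u_x)^2+(u^\phi)^2-(u_x^\phi)^2 .$$
Thus $|b(\eta)|^2$ is at most three times the sum of the squared moduli of the three corresponding coefficients. Summing over $\eta$ and applying Parseval's identity to each of these functions gives the remaining terms.
\end{proof}

We call $B\subseteq G$ \emph{$\delta$-irregular} if $|B\cap H|\leq\delta|H|$ and $|B^T\cap H|\leq\delta|H|$ for every flat $H$.

\begin{lemma}\label{lem:irr}
If $B$ is nonempty and $\delta$-irregular, then
$$N\|D_B\|^2\lesssim q\,\mu(B)^{-1/2}+\delta^{2/3}\mu(B)^{-1}.$$
\end{lemma}

\begin{proof}
Take $a(\xi)=\E_{h\in B}\,e(-\tr\xi h)$ and put $\sigma=\|u\|_2$. Character orthogonality gives
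$$u_x(g)=q^nM_B(x,gx)-1,\qquad u^\phi(g)=q^nM_{B^T}(\phi,g^T\phi)-1,$$
$$u_x^\phi(g)=q\sum_{y:\ \phi\cdot y=\phi\cdot gx}M_B(x,y)-1 .$$
In particular $u=\sum_xu_x$ is real and has degree at most $1$. The first formula, together with \eqref{eq:row} and \eqref{eq:orth}, shows that
\begin{equation}\label{eq:Dsigma}
\|D_B\|^2\leq (q-1)q^{-n}\sum_x\|u_x\|_2^2\leq \sigma^2/N .
\end{equation}

The entries of $M_B$ and $M_{B^T}$ are at most $\delta/(\mu(B)|X|)$. Also $\delta\geq\mu(B)$, because the flats $G_{x,y}$ with a fixed $x$ partition $G$. Therefore $u_x$, $u^\phi$ and $u_x^\phi$ are all bounded in absolute value by $2\delta/\mu(B)$. Proposition \ref{prop:bil} and \eqref{eq:orth} now give
$$\E_\M u^4\lesssim q^2\sigma^4+\delta^2\mu(B)^{-2}\sigma^2 .$$
By the definition of $a$ we have $\E_Bu=\sigma^2$. So Lemma \ref{lem:transfer}(1) yields
$$\sigma^8\lesssim q^2\mu(B)^{-1}\sigma^4+\delta^2\mu(B)^{-3}\sigma^2 .$$
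It follows that $\sigma^2\lesssim q\mu(B)^{-1/2}+\delta^{2/3}\mu(B)^{-1}$, and we conclude by \eqref{eq:Dsigma}.
\end{proof}

When $\delta$ is close to $1$, Lemma \ref{lem:irr} is no better than Plancherel's theorem. This cannot be avoided, since a union of a few flats $G_{x_0,y}$ has $N\|D_B\|^2\gtrsim\mu(B)^{-1}$. However, for a set made of dense subsets of flats, the large entries of $D_B$ lie in known positions and are positive, while Lemma \ref{lem:red} requires $\T$ to be negative. The next section exploits this.

\section{A Geometric Estimate}\label{sec:geo}

Borrowing the terminology of \cite{Le1}, we call $B\subseteq G$ \emph{$(\delta,\delta')$-regular} if it is given as a disjoint union of nonempty sets $B_H\subseteq H$, indexed by distinct flats $H$, whose relative densities $\delta_H=|B_H|/|H|$ satisfy $\delta\leq\delta_H\leq\delta'$. These flats form the \emph{frame} of $B$. They are allowed to intersect each other.

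\begin{lemma}\label{lem:greedy}
Let $0<\delta_0\leq\delta_1$ and let $A\subseteq G$ be nonempty. There is a set $B$, contained in $A$ or in $A^T$, such that $|B|\geq|A|/5$ and $B$ is $\delta_0$-irregular, $(\delta_0,\delta_1)$-regular or $(\delta_1,1)$-regular.
\end{lemma}

\begin{proof}
If some flat or transposed flat contains the current set with relative density greater than $\delta_0$, remove the intersection and record it. Starting from $A$, repeat this until it is no longer possible. Nothing is selected twice, and what remains is $\delta_0$-irregular. Sort the recorded pieces into four classes, according to whether they came from a flat or a transposed flat, and whether their relative density is at most $\delta_1$ or not. The remainder, or the union of one of these classes, contains a fifth of $A$. Transposing it if necessary gives $B$.
\end{proof}

For a flat $H$, let $\Delta_H$ be the matrix with $\Delta_H(x,y)=1$ if $H=G_{x,y}$ and $\Delta_H(x,y)=0$ otherwise. It has $q-1$ nonzero entries, and different flats give disjoint supports. For a nonempty regular set $B$ we write
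$$D_B=P_B+R_B,\qquad P_B=\sum_{H}\frac{|B_H|}{|B|}\Delta_H ,$$
where the sum is over the frame. The entries of $P_B$ are nonnegative and sum to $q-1$. The next estimate for $R_B$ improves as the flats become richer, which is opposite to the behavior of Lemma \ref{lem:irr}.

\begin{lemma}\label{lem:reg}
Let $B$ be nonempty and $(\delta,\delta')$-regular, with $\delta>0$. Then every entry of $R_B$ is at least $-|X|^{-1}$, and
$$N\|P_B\|^2\leq \delta'\mu(B)^{-1},\qquad N\|R_B\|^2\leq 9q\,\delta^{-1}.$$
\end{lemma}

\begin{proof}
The entries of $P_B$ are at most $\delta'/(\mu(B)|X|)$ and sum to $q-1$. This gives the bound for $P_B$.

The matrix $R_B$ is a convex combination of the matrices $R_H=D_{B_H}-\Delta_H$, so it suffices to prove the other two claims for each $R_H$. Let $H=G_{x_0,y_0}$. Since $M_{B_H}\geq\Delta_H$ entrywise, we have $R_H\geq-|X|^{-1}$. The rows of $R_H$ indexed by multiples of $x_0$ are identically $-|X|^{-1}$, and they contribute $(q-1)/|X|=1/N$ to $\|R_H\|^2$. By \eqref{eq:row}, the other rows contribute at most
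$$S=\sum_{x\notin Fx_0}\sum_{y\in V}w(x,y)^2,\qquad\text{where } w(x,y)=M_{B_H}(x,y)-q^{-n}.$$

Let $\Phi(g)=\sum_{x\notin Fx_0}w(x,gx)$. Each row of $w$ sums to zero, so $\E_{B_H}\Phi=S$. Now let $g$ be uniform in $\M_{x_0,y_0}$. For $x\notin Fx_0$ the vector $gx$ is uniform in $V$, so $w(x,gx)$ has mean zero. The vectors $gx$ and $gx'$ are independent random variables unless $x$ and $x'$ lie in a common two-dimensional subspace containing $x_0$. Grouping the terms of $\Phi$ by these subspaces and applying Cauchy--Schwarz within each group, we get $\E_{\M_{x_0,y_0}}\Phi^2\leq q^{2-n}S$. Lemma \ref{lem:transfer}(2) gives $S^2\leq4\delta^{-1}q^{2-n}S$. Hence $NS\leq 8q/\delta$, and the claim follows.
\end{proof}

Let $r_B(x)=\sum_yP_B(x,y)$ and $c_B(y)=\sum_xP_B(x,y)$. For regular sets $B_1,B_2,B_3$, abbreviate $P_i=P_{B_i}$, and similarly for $R_i$, $r_i$ and $c_i$. Replacing each entry of $R_i$ by its lower bound $-|X|^{-1}$ gives
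\begin{equation}\label{eq:signs}
\begin{aligned}
\T(P_1,R_2,P_3)&\geq-|X|^{-1}\textstyle\sum_x r_1(x)r_3(x)\geq -\|r_1\|_\infty/N,\\
\T(P_1,P_2,R_3)&\geq-|X|^{-1}\textstyle\sum_y c_1(y)r_2(y)\geq -\|c_1\|_\infty/N,\\
\T(R_1,P_2,P_3)&\geq-|X|^{-1}\textstyle\sum_z c_2(z)c_3(z)\geq -\|c_3\|_\infty/N.
\end{aligned}
\end{equation}
These bounds will suffice unless much of the frame consists of flats $G_{x,y}$ with a common $x$ or a common $y$, as happens for the sets \eqref{eq:ked}. To treat that case we must discard pairs of points that span rich lines in $\PP$. The following lemma shows that there are few of them. It is a variant of the second moment incidence bounds of \cite{Al, Vi}. The proof needs $d$ to be an integer, and this is why Theorem \ref{thm:main} depends on the parity of $n$.

\begin{lemma}\label{lem:rich}
Let $\nu$ and $\nu'$ be probability measures on $\PP$ that give each point mass at most $\eta$. Let $\Omega$ be the set of ordered pairs of distinct points that span a line $\ell$ with $\nu(\ell)\geq2q^{-d}$. Then
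$$(\nu'\times\nu)(\Omega)\leq3(\eta q^d)^{1/2}.$$
\end{lemma}

\begin{proof}
We may assume that $\eta q^d\leq1$. Let $W\subseteq\PP$ be the kernel of a uniformly random linear map from $V$ to $F^d$. Each point lies in $W$ with probability $q^{-d}$, and these events are pairwise independent. Thus $\nu(W)$ and $\nu'(W)$ have mean $q^{-d}$ and variance at most $\eta q^{-d}$.

If $W$ contains a pair from $\Omega$, then it contains the line through that pair, and so $\nu(W)\geq2q^{-d}$. In that case $\nu(W)\leq2|\nu(W)-q^{-d}|$. Therefore
$$q^{-2d}(\nu'\times\nu)(\Omega)=\E\,(\nu'\times\nu)\big(\Omega\cap(W\times W)\big)\leq2\,\E\big[\nu'(W)\,|\nu(W)-q^{-d}|\big].$$
By Cauchy--Schwarz the right side is at most $2(2q^{-2d})^{1/2}(\eta q^{-d})^{1/2}$, which proves the lemma.
\end{proof}

We can now improve the first inequality in \eqref{eq:signs} in the remaining case.

\begin{proposition}\label{prop:star}
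Let $K\geq1$, $0<\delta\leq1$ and $x_0\in X$. Let $B_-$ be $(0,\delta)$-regular and let $B_+$ be $(\delta,1)$-regular. Suppose that both sets have density at least $Kq^{-d}$, and that both frames consist of flats of the form $G_{x_0,y}$. Then $\|c_{B_-}\|_\infty\leq K^{-1}$ and
$$\T(P_{B_-},R_{B_+},P_{B_-})\geq-9K^{-1/2}N^{-1}.$$
\end{proposition}

\begin{proof}
Let $p_\pm(y)=M_{B_\pm}(x_0,y)$. These are probability measures on $V$ supported on $X$, and we let $\nu_\pm$ be their images on $\PP$. We have $P_{B_\pm}(tx_0,ty)=p_\pm(y)$ for $t\in F^*$, and all other rows of $P_{B_\pm}$ vanish. The hypotheses give
\begin{equation}\label{eq:pbound}
\|p_-\|_\infty\leq\frac{\delta q^d}{K|X|},\qquad \|p_+\|_\infty\leq\frac{q^d}{K|X|}.
\end{equation}
So $\nu_\pm$ give each point mass at most $q^d/(KN)$. By \eqref{eq:num} this is at most $\eta:=K^{-1}q^{-d}$. Since $c_{B_-}(y)=\nu_-([y])$, the first claim follows.

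The matrix $M_{B_+}-P_{B_+}$ vanishes on the rows indexed by multiples of $x_0$ and agrees with $M_{B_+}$ on the other rows. Using also that $R_{B_+}(ty,tz)=R_{B_+}(y,z)$, we find
\begin{equation}\label{eq:Z}
\T(P_{B_-},R_{B_+},P_{B_-})=(q-1)\sum_{y,z\in X}p_-(y)R_{B_+}(y,z)p_-(z)=\frac{|X|\,\E_{B_+}Z-1}{N},
\end{equation}
where
$$Z(g)=\sum_{y\notin Fx_0}p_-(y)p_-(gy).$$
We bound the average of $Z$ from below on each flat in the frame of $B_+$.

Fix $w$ with $p_+(w)>0$, and let $B_w=B_+\cap G_{x_0,w}$. Define $p^w(z)=p_-(z)$ if $z\notin Fw$ and the line $\ell$ through $[w]$ and $[z]$ has $\nu_-(\ell)<2q^{-d}$. Put $p^w(z)=0$ otherwise. Then
$$Z(g)\geq Z_w(g):=\sum_{y\notin Fx_0}p_-(y)p^w(gy).$$
Let $g$ be uniform in $\M_{x_0,w}$. The mean of $Z_w$ is
$$m_w=q^{-n}\big(1-\nu_-([x_0])\big)\sum_zp^w(z).$$
For $y,y'\notin Fx_0$, the random variables $p^w(gy)$ and $p^w(gy')$ are independent unless $y'=sy+tx_0$ with $s\neq0$. In that case $gy'=s\,gy+tw$. As these variables are nonnegative, their covariance is at most the expectation of their product. Hence
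$$\E_{\M_{x_0,w}}(Z_w-m_w)^2\leq q^{-n}\sum_{y\notin Fx_0}\ \sum_{s\neq0,\ t}p_-(y)p_-(sy+tx_0)\sum_zp^w(z)p^w(sz+tw).$$
Bound $p_-(sy+tx_0)$ by $\|p_-\|_\infty$ and sum first over $s$ and $t$. If $p^w(z)\neq0$, then the vectors $sz+tw$ are distinct and lie over a line of $\nu_-$-measure less than $2q^{-d}$. With \eqref{eq:pbound} we obtain
$$\E_{\M_{x_0,w}}(Z_w-m_w)^2\leq2q^{-n-d}\|p_-\|_\infty\leq\frac{2\delta}{K|X|^2}.$$
The set $B_w$ has relative density at least $\delta$ in $G_{x_0,w}$. So Lemma \ref{lem:transfer}(2), applied to $Z_w-m_w$, gives
\begin{equation}\label{eq:Zw}
|X|\,\E_{B_w}Z\geq|X|m_w-3K^{-1/2}.
\end{equation}

We now average over $w$ with the weights $p_+(w)=|B_w|/|B_+|$. The pairs $(w,z)$ with $z\in Fw$ have $(p_+\times p_-)$-measure at most $\eta$. By Lemma \ref{lem:rich}, the other pairs that were discarded have measure at most $3K^{-1/2}$. Thus
$$\sum_wp_+(w)\sum_zp^w(z)\geq1-\eta-3K^{-1/2}.$$
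Since $|X|q^{-n}=1-q^{-n}$ and $\nu_-([x_0])\leq\eta$, it follows from \eqref{eq:Zw} that
$$|X|\,\E_{B_+}Z\geq1-q^{-n}-2\eta-6K^{-1/2}.$$
Densities are at most $1$, so $K\leq q^d$ and $q^{-n}\leq K^{-1}$. The right side is therefore at least $1-9K^{-1/2}$, and we conclude by \eqref{eq:Z}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The lower bound is proved in the appendix. The preimage in $\SL_n(F)$ of a product-free subset of $\PSL_n(F)$ is product-free, which gives the middle inequality. For $n=4$ the upper bound is \eqref{eq:old}. It remains to prove the upper bound for $n=10$ and $n\geq12$.

Let $K$ be a sufficiently large absolute constant, and suppose for a contradiction that $A\subseteq G$ is product-free with $\mu(A)\geq Kq^{-d}$. We may replace $A$ by $A^T$ or $A^{-1}$ whenever convenient. Every subset of $A$ used below has density at least $Kq^{-d}/60$. For any three such subsets, Lemma \ref{lem:red} gives
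\begin{equation}\label{eq:neg}
\T(D_{B_1},D_{B_2},D_{B_3})\leq-\frac{3}{4N}.
\end{equation}

Set
$$\delta_0=K^{1/2}qN^{-1/3},\qquad\delta_1=K^{3/4}q^{-d}N^{1/3}.$$
By \eqref{eq:num} we have $\delta_0\leq\delta_1$. Let $B$ be the set provided by Lemma \ref{lem:greedy}, so that $\mu(B)\geq Kq^{-d}/5$. There are three cases.

\medskip
\noindent\emph{Case 1: $B$ is $\delta_0$-irregular.} Lemma \ref{lem:irr} and \eqref{eq:num} give
$$N\|D_B\|^2\lesssim K^{-1/2}q^{1+d/2}+K^{-2/3}q^{2/3+d}N^{-2/9}\lesssim K^{-1/2}N^{1/3}.$$
By \eqref{eq:HS} we have $|\T(D_B,D_B,D_B)|\lesssim K^{-3/4}N^{-1}$, contradicting \eqref{eq:neg}.

\medskip
\noindent\emph{Case 2: $B$ is $(\delta_0,\delta_1)$-regular.} Lemma \ref{lem:reg} gives
$$N\|D_B\|^2\lesssim\delta_1K^{-1}q^d+q\delta_0^{-1}\lesssim K^{-1/4}N^{1/3}.$$
Hence $|\T(D_B,D_B,D_B)|\lesssim K^{-3/8}N^{-1}$, which again contradicts \eqref{eq:neg}.

\medskip
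\noindent\emph{Case 3: $B$ is $(\delta_1,1)$-regular.} Let $B_1,B_2,B_3$ be any $(\delta_1,1)$-regular subsets of $A$ of density at least $Kq^{-d}/60$. By Lemma \ref{lem:reg},
$$\|P_i\|^2\lesssim K^{-1}q^dN^{-1},\qquad\|R_i\|^2\lesssim K^{-3/4}q^{1+d}N^{-4/3}.$$
Substitute $D_{B_i}=P_i+R_i$ into \eqref{eq:neg} and expand. The term $\T(P_1,P_2,P_3)$ is nonnegative. By \eqref{eq:HS} and \eqref{eq:num},
$$|\T(R_1,R_2,R_3)|\lesssim K^{-9/8}\big(q^{1+d}N^{-4/3}\big)^{3/2}\leq K^{-9/8}N^{-1}.$$
In the same way, each of the three terms with exactly two factors $R_i$ has absolute value
$$\lesssim K^{-5/4}q^{1+3d/2}N^{-11/6}\leq K^{-5/4}N^{-1}.$$
We are left with
\begin{equation}\label{eq:PPR}
\T(P_1,R_2,P_3)+\T(P_1,P_2,R_3)+\T(R_1,P_2,P_3)\leq-\frac1{2N}.
\end{equation}

We use \eqref{eq:PPR} twice. First take $B_1=B_2=B_3=B$. Comparing with \eqref{eq:signs} gives $\|r_B\|_\infty+2\|c_B\|_\infty\geq1/2$, so one of the two norms is at least $1/6$. Now $r_B(x)$ is the proportion of $B$ that lies in the pieces $B_H$ with $H$ of the form $G_{x,y}$ for some $y$, and $c_B$ has the symmetric description. Inversion takes $G_{x,y}$ to $G_{y,x}$, so after replacing $A$ by $A^{-1}$ if necessary, we may assume that $r_B(x_0)\geq1/6$ for some $x_0\in X$. Let $B^*$ be the union of the pieces $B_H$ with $H$ of the form $G_{x_0,y}$. Then $\mu(B^*)\geq Kq^{-d}/30$.

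Choose a median value $\delta$ of the relative densities $\delta_H$ of these pieces, weighting each piece by its size. Let $B_-$ be the union of the pieces of $B^*$ with $\delta_H\leq\delta$, and let $B_+$ be the union of those with $\delta_H\geq\delta$. Both sets are $(\delta_1,1)$-regular and contain at least half of $B^*$. They satisfy the hypotheses of Proposition \ref{prop:star} with $K/60$ in place of $K$.

Now take $(B_1,B_2,B_3)=(B_-,B_+,B_-)$ in \eqref{eq:PPR}. By Proposition \ref{prop:star}, the first term is at least $-9(K/60)^{-1/2}N^{-1}$. By \eqref{eq:signs} and the bound for $\|c_{B_-}\|_\infty$ in the same proposition, each of the other two terms is at least $-60K^{-1}N^{-1}$. For large $K$ this contradicts \eqref{eq:PPR}, and the proof is complete.

\section{Additional Remarks}

We close with some comments on what has and has not been proved.

\begin{itemize}
\item The theorem does not cover $n=2,3$, $5\leq n\leq9$ or $n=11$. For these values at least one inequality in \eqref{eq:num} fails, and we do not determine the exponent. In particular, we make no progress on the case of $\SL_2(\mathbb{F}_p)$ raised in \cite{Gr}.

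\item The constants do not depend on $n$, so the result also applies to a fixed field and growing rank. For instance, $\alpha(\SL_n(\mathbb{F}_2))$ is comparable to $2^{-n/2}$.

\item The proof loses only constant factors, but we have not tried to optimize them. It would be interesting to know whether the extremal sets have the form \eqref{eq:ked} up to inversion and transposition, in analogy with \cite{KLM}, and to find the exponents for the other classical groups.
\end{itemize}

\section{Appendix: The lower bound}

Here we give the examples. They have Kedlaya's form \eqref{eq:ked}, but the set $U$ is taken inside a subspace. For even $n$ it is a cone with vertex $x_0$, so that a single event of constant probability forces $gU$ to miss $U$.

\begin{lemma}\label{lem:lower}
For every $n\geq3$ and every finite field $F$, we have $\alpha(\PSL_n(F))\geq q^{-d}/48$.
\end{lemma}

\begin{proof}
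Fix a subspace $W\subset V$ of codimension $d$ and a nonzero vector $x_0\in W$. A bar will denote the image in $\overline V=V/Fx_0$. If $n$ is odd, let $U=W\setminus Fx_0$. If $n$ is even, the projective space of $\overline W$ has at least three points. Choose a subset $U_0$ containing between a third and a half of them, and let $U$ be the set of vectors in $W\setminus Fx_0$ that lie over $U_0$. In both cases
$$|U|\geq\tfrac13(q^{n-d}-q)\geq\tfrac16q^{n-d}.$$

Let $A=\{g\in G: gx_0\in U,\ gU\cap U=\emptyset\}$. If $g,h\in A$, then $ghx_0$ lies in $gU$ and hence not in $U$. So $A$ is product-free. As $U$ is invariant under scalars, $A$ is a union of cosets of the center of $G$. Its image in $\PSL_n(F)$ is therefore product-free and has the same density.

A uniformly random $g\in G$ satisfies $gx_0\in U$ with probability $|U|/|X|\geq q^{-d}/6$. Condition on a value $gx_0=y\in U$. Then $W_g=g^{-1}W$ contains $x_0$. The stabilizer of $x_0$ acts on $\overline V$ as the full special linear group, so $\overline{W_g}$ is uniformly distributed among the subspaces of $\overline V$ of dimension $n-d-1$. Since $\overline W$ has codimension $d\leq n-d-1$ in $\overline V$, we have $\overline{W_g}+\overline W=\overline V$ with probability at least $\prod_{i=1}^d(1-q^{-i})>1/4$. On this event
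$$\dim(\overline{W_g}\cap\overline W)=n-1-2d.$$

If $n$ is odd this dimension is zero, so $W_g\cap W=Fx_0$ and $W_g$ misses $U$. If $n$ is even the intersection is a single point of the projective space of $\overline W$. By symmetry this point is uniformly distributed. With probability at least $1/2$ it lies outside $U_0$, and then $W_g$ again misses $U$. Finally, $W_g\cap U=\emptyset$ means that $gU$ is disjoint from $W$, and hence from $U$. Thus $\mu(A)\geq\frac16\cdot\frac14\cdot\frac12\,q^{-d}$.
\end{proof}

\end{document}
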